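\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem*}{Covariogram Problem for Indecomposable Bodies}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bd}{\operatorname{bd}}
\newcommand{\mean}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{The Covariogram Problem for Smooth Bodies,\\ Strictly Convex Bodies and Polytopes in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The covariogram of a convex body $K$ in $\R^n$ records the volumes of the intersections of $K$ with its translates. For $n\le3$ it determines $K$ up to translations and reflections. For $n\ge4$ it does not, because reflecting one factor of a Cartesian product leaves it unchanged. We prove that, in every dimension, the covariogram determines each $C^1$ regular body and each strictly convex body among all convex bodies. We also prove that reflecting factors is the only ambiguity for polytopes of any dimension and for arbitrary convex bodies of dimension at most five.

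\medskip\noindent\emph{Mathematics Subject Classification.} Primary 52A20; Secondary 52A22, 52B11, 42B10, 32A15.

\noindent\emph{Key words and phrases.} Covariogram, direct summand, Laplace transform, phase retrieval, surface area measure.
\end{abstract}

\section{Introduction}

Let $K$ be a convex body in $\R^n$, $n\ge2$. Its \emph{covariogram} is
\[
g_K(x):=V(K\cap(K+x)),\qquad x\in\R^n,
\]
where $V$ denotes volume. Knowing $g_K$ amounts to knowing the modulus of the Fourier transform of $\mathbf 1_K$. We call $K$ \emph{determined} if every convex body $L$ with $g_L=g_K$ is a translate of $K$ or of $-K$. Matheron \cite{Mat} asked whether every convex body is determined. This is true for $n=2$ by Averkov and Bianchi \cite{AB}, and for $n=3$ by recent work of Liu, Lu, Sun and Yang \cite{LLSY}. It is false for $n\ge4$, since $K_1\times K_2$ and $K_1\times(-K_2)$ have the same covariogram; see Bianchi \cite{B05}.

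We write $K=K_1\oplus\dots\oplus K_m$ if $K$ is the Minkowski sum of convex sets $K_i$ parallel to linearly independent subspaces. The body $K$ is \emph{directly indecomposable} if it is not a direct sum of two sets of positive dimension. What remains of Matheron's question is the following; compare \cite[Section~1]{AB} and \cite[Section~1]{B09}.

\begin{problem*}
Is every directly indecomposable convex body determined?
\end{problem*}

We give a positive answer in four cases. No assumption is made on the competing body $L$.

\begin{theorem}\label{main}
A convex body $K$ in $\R^n$ is determined if one of the following conditions holds.
\begin{enumerate}[(i)]
\item $K$ is $C^1$ regular.
\item $K$ is strictly convex or, more generally, all its proper faces have dimension less than $n/2$.
\item $K$ is directly indecomposable and $n\le5$.
\item $K$ is a directly indecomposable polytope.
\end{enumerate}
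\end{theorem}

\begin{corollary}\label{class}
Let $K=K_1\oplus\dots\oplus K_m$, where each $K_i$ satisfies one of (i)--(iv) in its affine hull. Then a convex body $L$ satisfies $g_L=g_K$ if and only if it is a translate of $(\pm K_1)\oplus\dots\oplus(\pm K_m)$ for some choice of signs. This applies to every polytope and to every convex body of dimension at most five.
\end{corollary}

Three questions are raised in \cite{AB}. The first asks which four-dimensional polytopes are determined. By Corollary~\ref{class}, a convex body in $\R^4$ fails to be determined exactly when it is a direct sum of two planar bodies, neither of which is centrally symmetric. The second asks for undetermined bodies that are not products. There are none among polytopes and none for $n\le5$. The third concerns bodies of class $C^2_+$ in $\R^3$ and was answered in \cite{LLSY}. Case (i) answers it in all dimensions, with no curvature assumption.

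Earlier results for $n\ge4$ needed much stronger hypotheses. Goodey, Schneider and Weil \cite{GSW} treated simplicial polytopes $P$ with $P$ and $-P$ in general relative position. Bianchi \cite{B16} proved uniqueness within the class $C^{r}_+$, where $r\ge8$ depends on $n$ and tends to infinity with $n$. Arbitrary polytopes had been treated for $n=2$ by Nagel \cite{Nag} and for $n=3$ by Bianchi \cite{B09}. We refer to \cite{B23} for a survey.

Cases (i)--(iii) are derived from the following statement, which holds for all convex bodies. Here $S_K$ is the surface area measure of $K$, and $w_A$ is the width function of $A$.

\begin{theorem}\label{struct}
Let $K$ and $L$ be convex bodies in $\R^n$ with $g_K=g_L$. Then there are compact convex sets $A$ and $B$ such that
\[
K=A+B,\qquad L=A-B,\qquad w_A\,(S_K-S_L)=0,\qquad w_B\,(S_K-S_{-L})=0.
\]
If $L$ is a translate neither of $K$ nor of $-K$, then $\dim A\le n-2$ and $\dim B\le n-2$.
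\end{theorem}

Our starting point is a factorization of Laplace transforms, with associated vector fields, due to Liu, Lu, Sun and Yang (Proposition~\ref{llsy}). The idea of taking weak limits of these fields in boundary layers is also theirs. They use it to show that, for $n=3$, the odd parts of $S_K$ and $S_L$ differ by a Lipschitz factor which equals $\pm1$ on their support. We carry out such a comparison in dimension $n$, with a different localization, and identify the limits as support functions of Minkowski summands. The main technical work is in Section~\ref{sec:bd}. Case (iv) has an independent algebraic proof, given in Section~\ref{sec:poly}.

We do not settle the problem for arbitrary convex bodies when $n\ge6$. In a counterexample, the sets $A$ and $B$ of Theorem~\ref{struct} would both have codimension at least two and would have a direction in common.

\section{Preliminaries}

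We follow \cite{Sch} for convex geometry. For a compact convex set $M$ we denote by $h_M$ its support function and by $M_u$ its face with outer normal $u$. We put $w_M(u):=h_M(u)+h_M(-u)$. On the boundary of a convex body, $\sigma$ is the area measure and $\nu$ is the outer unit normal, defined almost everywhere. We write $\check f(\zeta):=f(-\zeta)$ and $t^-:=\max\{-t,0\}$. The letters $c$ and $C$ stand for positive constants. The \emph{Laplace transform} of $M$ is the entire function
\[
F_M(\zeta):=\int_M e^{\zeta\cdot x}\,dx,\qquad \zeta\in\C^n,
\]
where the integral is taken in the affine hull of $M$. For real $\eta$ we have $r^{-1}\log F_M(r\eta)\to h_M(\eta)$ as $r\to\infty$.

The equality $g_K=g_L$ is equivalent to $F_K\check F_K=F_L\check F_L$. It implies
\begin{equation}\label{basic}
V(K)=V(L),\qquad K-K=L-L,\qquad S_K+S_{-K}=S_L+S_{-L}.
\end{equation}
The last identity holds because the derivative of $g_K$ at $o$ in direction $w$ is $-\frac12\int|w\cdot u|\,dS_K(u)$, and the cosine transform is injective on even measures.

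The next lemma is known; see \cite{B09}. Together with Theorem~\ref{main}, it gives Corollary~\ref{class}.

\begin{lemma}\label{split}
Let $K=K_1\oplus\dots\oplus K_m$ be a convex body, with $K_i$ spanning the subspace $E_i$.
\begin{enumerate}[I.]
\item Every Minkowski summand of $K$ is a direct sum of convex subsets of the $E_i$.
\item If $g_L=g_K$, then $L=L_1\oplus\dots\oplus L_m$ with $L_i\subseteq E_i$ and $g_{L_i}=g_{K_i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a linear map the $E_i$ are orthogonal. Let $K=A+B$ and $u_i\in E_i$. Then $h_A(\sum u_i)\le\sum h_A(u_i)$, and likewise for $B$. The sum of these two inequalities is an equality, so both are equalities. This proves Part~I. Since $L$ is a summand of $K-K$, it splits in the same way. Then $\prod g_{L_i}=\prod g_{K_i}$, so $g_{L_i}$ is a multiple of $g_{K_i}$. The multiple is $1$ because $\int g_M=g_M(o)^2$ for every convex body $M$.
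\end{proof}

\section{Factorization of the Laplace transform and Minkowski summands}

In this section $K$ and $L$ are convex bodies with $g_K=g_L$. The following is \cite[Lemmas~3.1 and~3.2]{LLSY}, proved there for every $n$ and restated here for Laplace transforms.

\begin{proposition}[Liu, Lu, Sun and Yang]\label{llsy}
There are entire functions $\alpha,\beta$ of exponential type on $\C^n$, positive on $\R^n$, with
\[
F_K=\alpha\beta,\qquad F_L=\alpha\check\beta.
\]
There are fields $X_K\in L^2(K;\R^n)$ and $X_L\in L^2(L;\R^n)$ with Laplace transforms $\beta\nabla\alpha-\alpha\nabla\beta$ and $\check\beta\nabla\alpha-\alpha\nabla\check\beta$, respectively. For $M\in\{K,L\}$ and all $\eta\in\R^n$ they satisfy $\int_Me^{\eta\cdot x}|X_M|^2dx\le CF_M(\eta)$.
\end{proposition}

Let $\gamma\in\{\alpha,\beta\}$. We call $a\in L^2(M;\R^n)$ a \emph{$\gamma$-field} on the convex body $M$ if, for all $\eta\in\R^n$,
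\begin{equation}\label{field}
\int_Me^{\eta\cdot x}a\,dx=F_M(\eta)\nabla\log\gamma(\eta),\qquad \int_Me^{\eta\cdot x}|a|^2dx\le CF_M(\eta).
\end{equation}
Thus $\frac12(x+X_K(x))$ and $\frac12(x+X_L(x))$ are $\alpha$-fields on $K$ and $L$. Similarly, $\frac12(x-X_K(x))$ and $\frac12(x+X_L(-x))$ are $\beta$-fields on $K$ and $-L$. By \eqref{field}, $\nabla\log\gamma$ is bounded on $\R^n$.

We do not know that $\alpha$ and $\beta$ grow regularly, so we average over scales. For a function $\varphi$ of $r\ge1$ put
\[
\mean{\varphi(r)}_T:=\frac1{\log T}\int_1^T\varphi(r)\,\frac{dr}r .
\]
The next proof uses plurisubharmonic limit functions, as in Hörmander and Sigurdsson \cite{HS}.

\begin{lemma}\label{AB}
There are compact convex sets $A,B$ with $K=A+B$ and $L=A-B$, and a sequence $T_j\to\infty$, such that for every $\eta\in\R^n$
\begin{equation}\label{limit}
\mean{\eta\cdot\nabla\log\alpha(r\eta)}_{T_j}\to h_A(\eta),\qquad \mean{\eta\cdot\nabla\log\beta(r\eta)}_{T_j}\to h_B(\eta).
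\end{equation}
\end{lemma}

\begin{proof}
For $\gamma\in\{\alpha,\beta\}$ put $v^\gamma_T(\zeta):=\mean{r^{-1}\log|\gamma(r\zeta)|}_T$. These functions are plurisubharmonic, are at most $C|\zeta|+C/\log T$, and tend to $0$ at the origin. They are uniformly Lipschitz on $\R^n$. Hence, along a sequence $T_j\to\infty$, they converge in $L^1_{\rm loc}(\C^n)$ to a plurisubharmonic function $v^\gamma\le C|\zeta|$, and pointwise on $\R^n$ to a function $h^\gamma\le v^\gamma$; see \cite[Section~3.2]{Hor}. The functions $r^{-1}\log|\gamma(r\zeta)|$, $r\ge1$, are bounded in $L^1_{\rm loc}$. So the averaging makes $v^\gamma$ positively homogeneous of degree one.

From $F_K=\alpha\beta$ and $F_L=\alpha\check\beta$ we get
\[
v^\alpha(\zeta)+v^\beta(\zeta)\le h_K(\re\zeta),\qquad h^\alpha+h^\beta=h_K,\qquad h^\alpha+\check h^\beta=h_L.
\]
The first two relations force $v^\gamma=h^\gamma$ on $\R^n$.

For $\xi\in\R^n$ the function $z\mapsto v^\gamma(z\xi)$ is subharmonic and positively homogeneous, hence convex. Since $\gamma$ is real on $\R^n$, it takes the same value at $z=\pm i$. Thus $v^\gamma(i\xi)\ge0$. As $v^\alpha(i\xi)+v^\beta(i\xi)\le0$, both functions vanish on $i\R^n$.

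Now fix $\xi,\eta\in\R^n$ and consider $\varphi(z):=v^\gamma(i\xi+z\eta)$. It has at most linear growth and vanishes on the imaginary axis. By homogeneity and upper semicontinuity, $\limsup_{t\to+\infty}\varphi(t)/t\le h^\gamma(\eta)$. We apply the Phragmén--Lindelöf principle to $\varphi(z)-(h^\gamma(\eta)+\varepsilon)\re z$, first in the two right quadrants and then in the right half-plane. This gives
\[
v^\gamma(\eta+i\xi)\le h^\gamma(\eta).
\]
The three lines theorem, applied to $z\mapsto v^\gamma(\eta_0+z(\eta_1-\eta_0))$, now shows that $h^\gamma$ is convex. So $h^\alpha=h_A$ and $h^\beta=h_B$ for compact convex sets with $K=A+B$ and $L=A-B$.

Finally, integration by parts gives $\mean{\eta\cdot\nabla\log\gamma(r\eta)}_T=v_T^\gamma(\eta)+O(1/\log T)$, and \eqref{limit} follows.
\end{proof}

\section{Boundary values and surface area measures}\label{sec:bd}

The key to Theorem~\ref{struct} is that a $\gamma$-field has boundary values in an averaged sense, and that their normal component depends only on the normal.

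\begin{proposition}\label{trace}
Let $a$ be a $\gamma$-field on a convex body $M$. Let $h=h_A$ if $\gamma=\alpha$, and $h=h_B$ if $\gamma=\beta$. Then there is $\bar a\in L^2(\bd M;\R^n)$ with $\nu\cdot\bar a=h(\nu)$ almost everywhere such that, along a subsequence of $(T_j)$ and for all $w\in\R^n$,
\begin{equation}\label{traceeq}
\mean{r\int_{M\setminus(M+w/r)}a\,dx}_{T_j}\longrightarrow\int_{\bd M}(w\cdot\nu)^-\,\bar a\,d\sigma.
\end{equation}
\end{proposition}

The plan is as follows. Condition \eqref{field} prescribes the means of $a$ for exponential weights, and these weights concentrate on small caps of $M$. By compactness and the uniqueness theorem for Laplace transforms, this also controls the normal component of the means of $a$ over certain convex sets adapted to the caps (Lemma~\ref{local}). These sets vary slowly from point to point (Lemma~\ref{slow}), so the local information can be integrated over the boundary.

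\begin{lemma}\label{radial}
Fix $N\in\R^n\setminus\{o\}$. If $r\to\infty$ and $\eta=rN+o(r)$, then $N\cdot\nabla\log\gamma(\eta)-N\cdot\nabla\log\gamma(rN)\to0$.
\end{lemma}

\begin{proof}
Let $u=\eta/|\eta|$, and give $M$ the probability density proportional to $e^{\eta\cdot x}$. The volume of the section of $M$ at depth $s=h_M(u)-u\cdot x$, divided by $s^{n-1}$, is nonincreasing in $s$. Comparison with a gamma distribution shows that the mean of $s^2$ is at most $n(n+1)/|\eta|^2$.

By \eqref{field}, the vector $(\nabla^2\log\gamma)(\eta)\,u$ is the covariance of $a$ and $u\cdot x$. Its norm is therefore at most $C/|\eta|$. Since the Hessian is symmetric and $\nabla\log\gamma$ is bounded, the function $\psi(\eta):=u\cdot\nabla\log\gamma(\eta)$ satisfies $|\nabla\psi|\le C/|\eta|$. For $\eta=rN+o(r)$ we obtain
\[
N\cdot\nabla\log\gamma(\eta)=|N|\psi(\eta)+o(1)=|N|\psi(rN)+o(1).\qedhere
\]
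\end{proof}

Fix orthonormal coordinates $x=(y,t)\in\R^{n-1}\times\R$. Let $D$ be the interior of the projection of $M$ to $\R^{n-1}$. Over $D$ the body is given by $f(y)\le t\le f(y)+\ell(y)$, where $f$ is convex and $\ell>0$ is concave. For $r\ge1$ put
\[
\rho_r(y):=\int_{f(y)}^{f(y)+\ell(y)}e^{-rt}dt=\frac{e^{-rf(y)}(1-e^{-r\ell(y)})}{r},
\]
and $\rho_r:=0$ outside $D$. This function is log-concave. Let $G_r(y)$ and $Q_r(y)$ be the means of $a$ and of $|a|^2$ over the fiber above $y$, with weight $e^{-rt}$. Then $|G_r|^2\le Q_r$. For $\eta=(\eta',-r)$, condition \eqref{field} reads
\begin{equation}\label{fiber}
\int e^{\eta'\cdot y}\rho_rG_r=\nabla\log\gamma(\eta)\int e^{\eta'\cdot y}\rho_r,\qquad
\int e^{\eta'\cdot y}\rho_rQ_r\le C\int e^{\eta'\cdot y}\rho_r .
\end{equation}
For $y\in D$ define
\[
\Omega(y):=\{v\in\R^{n-1}:\rho_r(y+v)\rho_r(y-v)\ge e^{-1}\rho_r(y)^2\}.
\]
This is a symmetric convex neighborhood of $o$, and $y+\Omega(y)\subseteq D$. For small $\lambda>0$ let $E_\lambda\varphi(y)$ be the mean of $\varphi$ over $y+\lambda\Omega(y)$, and let $k_\lambda(y,y')$ be the kernel of $E_\lambda$. These objects depend on $r$. The sets $\Omega(y)$ are analogues of Macbeath regions, and the next argument is modeled on the standard one for those regions; compare \cite{ELR}.

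\begin{lemma}\label{slow}
As $\lambda\to0$, we have $\int_Dk_\lambda(y,y')\,dy=1+O(\lambda)$ uniformly in $y'$ and $r$. For each $\varphi\in L^2(D)$ we have $\|E_\lambda^*\varphi-\varphi\|_2\to0$ uniformly in $r$.
\end{lemma}

\begin{proof}
Adding an affine function to $\Phi:=-\log\rho_r$ does not change the sets $\Omega$. So, given $y$, we may assume $\Phi\ge0=\Phi(y)$. Let $y'=y+\lambda v_0$ and $v_0,v\in\Omega(y)$. By convexity,
\[
\Phi(y'+(1-\lambda)v)+\Phi(y'-(1-\lambda)v)\le2\lambda\Phi(y+v_0)+(1-\lambda)\le1+\lambda .
\]
Since $\Phi(y')\ge0$, this gives $\frac{1-\lambda}{1+\lambda}\Omega(y)\subseteq\Omega(y')$. In particular $y\in y'+\lambda\frac{1+\lambda}{1-\lambda}\Omega(y')$, so the roles of $y$ and $y'$ can be exchanged. Thus $\Omega(y)$ and $\Omega(y')$ agree up to factors $1+O(\lambda)$.

It follows that $\{y:k_\lambda(y,y')>0\}$ lies between the sets $y'+\lambda(1\pm C\lambda)\Omega(y')$, and that on this set $k_\lambda(y,y')=(1+O(\lambda))/\operatorname{vol}(\lambda\Omega(y'))$. This proves the first claim.

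Consequently the operators $E_\lambda$ are uniformly bounded on $L^1$ and $L^\infty$, hence on $L^2$. Their kernels vanish for $|y-y'|>\lambda\operatorname{diam}D$. So the second claim holds for uniformly continuous $\varphi$, and by density for all $\varphi$.
\end{proof}

\begin{lemma}\label{local}
Fix a small $\lambda>0$.
\begin{enumerate}[I.]
\item The quantities $E_\lambda Q_r(y)$ and $\int_DQ_r$ are bounded independently of $y$ and $r$.
\item If $f$ is differentiable at $y$ and $N=(\nabla f(y),-1)$, then $N\cdot E_\lambda G_r(y)-N\cdot\nabla\log\gamma(rN)\to0$ as $r\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\eta'$ minimizing $\int e^{\eta'\cdot(y'-y)}\rho_r(y')\,dy'$. The probability density proportional to $e^{\eta'\cdot y'}\rho_r(y')$ then has barycenter $y$. Choose a linear map $J$ such that, in the coordinates $y'=y+Jv$, this density becomes a density $p(v)$ with identity covariance. By the standard bounds for isotropic log-concave densities \cite[Section~5]{LV}, there are constants depending only on $n$ such that
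\begin{equation}\label{iso}
p(v)\ge c\quad\text{for }|v|\le c,\qquad p(v)\le Ce^{-c|v|}\quad\text{for all }v.
\end{equation}
Put
\[
\Omega':=J^{-1}\Omega(y)=\{v:p(v)p(-v)\ge e^{-1}p(o)^2\}.
\]
By \eqref{iso} and log-concavity, $\Omega'$ lies between two fixed balls centered at $o$, and $|\log p|$ is bounded on $\Omega'$ by a fixed constant.

\emph{Part I.} These facts and the inequality in \eqref{fiber} bound $E_\lambda Q_r(y)$. We integrate over $y$ and apply Lemma~\ref{slow} to bound $\int_DQ_r$.

\emph{Part II.} For each fixed $\Lambda>0$ we have
\[
\log\rho_r(y+v)-\log\rho_r(y)=-r\nabla f(y)\cdot v+o(1)\qquad\text{uniformly for }|v|\le\Lambda/r.
\]
So $\Omega(y)$ contains the ball of radius $\Lambda/r$ when $r$ is large. Since $\Lambda$ is arbitrary, the boundedness of $\Omega'$ gives $\|J^{-1}\|=o(r)$. The boundedness of $\log p$ on $\Omega'$ gives $\eta'=r\nabla f(y)+o(r)$. Put
\[
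H_r(v):=\bigl(N\cdot G_r(y+Jv)-N\cdot\nabla\log\gamma(rN)\bigr)\,p(v).
\]
By \eqref{fiber} and \eqref{iso}, $H_r$ is bounded in $L^2(e^{c|v|}dv)$.

For fixed $\theta$, multiplying $p$ by $e^{\theta\cdot v}$ amounts to replacing $\eta'$ by $\eta'+J^{-\top}\theta=r\nabla f(y)+o(r)$. Hence \eqref{fiber} and Lemma~\ref{radial} show that $\int e^{\theta\cdot v}H_r\,dv\to0$ for $|\theta|<c/2$. Every weak limit of $H_r$ thus has a Laplace transform vanishing near $o$, and is zero. So $H_r\to0$ weakly in $L^2$.

The quantity in Part~II is the integral of $H_r$ against $\mathbf 1_{\lambda\Omega'}/(p\operatorname{vol}(\lambda\Omega'))$. These functions form a relatively compact subset of $L^2$. Indeed, Blaschke's selection theorem applies to the sets $\Omega'$, and the bounded concave functions $\log p$ are uniformly Lipschitz on $\lambda\Omega'$. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{trace}]
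We first work in the coordinates fixed above. Extend $a$ by zero and put $a_r(y,\tau):=a(y,f(y)+\tau/r)$. By Lemma~\ref{local}, the family $a_r$ is bounded in
\[
\mathcal H:=L^2(D\times(0,\infty),e^{-\tau}dy\,d\tau).
\]
Along a subsequence, $\mean{a_r}_{T_j}$ converges weakly in $\mathcal H$. Since $a_r(y,\mu\tau)=a_{r/\mu}(y,\tau)$ for $0<\mu<1$, the limit is invariant under dilations of $\tau$. It is therefore a function $\bar a(y)$ of $y$ alone. We have
\[
G_r=(1-e^{-r\ell})^{-1}\int_0^\infty a_re^{-\tau}d\tau,
\]
so $\mean{G_r}_{T_j}\to\bar a$ weakly in $L^2$ on compact subsets of $D$.

Let $N(y):=(\nabla f(y),-1)$, and let $\varphi$ be continuous with compact support in $D$. By Lemma~\ref{slow} and the $L^2$ bound on $G_r$, the difference between $\int\varphi N\cdot G_r$ and $\int\varphi N\cdot E_\lambda G_r$ tends to zero with $\lambda$, uniformly in $r$. For fixed $\lambda$, Lemma~\ref{local} and bounded convergence give
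\[
\int\varphi N\cdot E_\lambda G_r=\int\varphi\,N\cdot\nabla\log\gamma(rN)\,dy+o(1)\qquad\text{as }r\to\infty.
\]
We average in $r$, use \eqref{limit}, and let $\lambda\to0$. This yields $N\cdot\bar a=h(N)$ almost everywhere.

Now let $\chi$ be continuous and supported in a small neighborhood of a point $(y_0,f(y_0))$ with $y_0\in D$. Write $w=(w',w_n)$. For large $r$, the part of $M\setminus(M+w/r)$ in the support of $\chi$ is described by
\[
0\le\tau<w_n+r\bigl(f(y-w'/r)-f(y)\bigr),\qquad \tau=r(t-f(y)).
\]
The upper bound for $\tau$ is uniformly bounded and tends to $-w\cdot N(y)$ almost everywhere. Thus $r\int_{M\setminus(M+w/r)}\chi a$ is the pairing of $a_r$ with functions that converge strongly in $\mathcal H$. Since $N\,dy=\nu\,d\sigma$, we obtain
\[
\mean{r\int_{M\setminus(M+w/r)}\chi a\,dx}_{T_j}\longrightarrow\int_{\bd M}\chi\,(w\cdot\nu)^-\,\bar a\,d\sigma .
\]

Every boundary point of $M$ has the form $(y_0,f(y_0))$ with $y_0\in D$, provided the $t$-axis points from it toward an interior point. So we may take a finite partition of unity $(\chi_i)$ near $\bd M$ consisting of functions as above, each with its own coordinates and its own limit $\bar a_i$. The field $\sum\chi_i\bar a_i$ has the required properties.
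\end{proof}

\begin{proof}[Proof of Theorem~\ref{struct}]
Take $A$ and $B$ from Lemma~\ref{AB}, and let $a_K$ and $a_L$ be $\alpha$-fields on $K$ and $L$. The convolutions $a_K*\mathbf 1_{-K}$ and $a_L*\mathbf 1_{-L}$ both have Laplace transform $\check\alpha\beta\check\beta\,\nabla\alpha$. Hence
\[
\int_{K\cap(K+z)}a_K=\int_{L\cap(L+z)}a_L\qquad\text{for all }z.
\]
Subtracting this from the case $z=o$ gives $\int_{K\setminus(K+z)}a_K=\int_{L\setminus(L+z)}a_L$.

Apply Proposition~\ref{trace} to both fields along a common subsequence. Let $m_K$ and $m_L$ be the images of the vector measures $\bar a_K\sigma$ and $\bar a_L\sigma$ under the Gauss maps, and put $m:=m_K-m_L$. Adding the resulting identities for $w$ and $-w$, we get
\[
\int|w\cdot u|\,dm(u)=0\qquad\text{for all }w.
\]
So $m$ is odd, and the scalar measure $u\cdot m$ is even. By Proposition~\ref{trace}, this scalar measure equals $h_A\,(S_K-S_L)$. But $S_K-S_L$ is odd by \eqref{basic}. Therefore $(h_A(u)+h_A(-u))(S_K-S_L)=0$.

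The same argument, with the $\beta$-fields on $K$ and $-L$, gives $w_B\,(S_K-S_{-L})=0$.

Suppose that $\dim A\ge n-1$. Then $w_A$ vanishes at no more than two unit vectors $\pm e$. So the odd measure $S_K-S_L$ is a multiple of $\delta_e-\delta_{-e}$. Its first moment is zero, so it vanishes. By Minkowski's uniqueness theorem \cite[Theorem~8.1.1]{Sch}, $L$ is a translate of $K$. In the same way, $\dim B\ge n-1$ implies that $L$ is a translate of $-K$.
\end{proof}

\section{Determination of smooth, strictly convex and low-dimensional bodies}

Throughout this section $g_L=g_K$, and $L$ is a translate neither of $K$ nor of $-K$. Let $A$ and $B$ be as in Theorem~\ref{struct}. Neither of them is centrally symmetric. After translating $K$ and $L$ we may assume that both sets contain $o$. Their linear hulls $U$ and $W$ satisfy
\begin{equation}\label{dims}
U+W=\R^n,\qquad \dim U\le n-2,\qquad \dim W\le n-2 .
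\end{equation}
We show that $K$ satisfies none of (i)--(iii).

\begin{proof}[Proof of Theorem~\ref{main}, cases (i) and (ii)]
Choose nonzero vectors $u\in U^\perp$ and $v\in W^\perp$. They are linearly independent, since $U^\perp\cap W^\perp=\{o\}$. The corresponding faces are $K_u=A+B_u$ and $K_v=A_v+B$. Both contain $A_v+B_u$, so $K$ is not $C^1$ regular. Their dimensions add up to at least $\dim U+\dim W\ge n$, so (ii) fails as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, case (iii)]
By \eqref{dims} we have $n\ge4$. If $n=4$, then $K=A\oplus B$ with $\dim A=\dim B=2$. Let $n=5$. Then either $K=A\oplus B$ with both summands of dimension at least two, or $\dim U=\dim W=3$ and $U\cap W$ is a line. It remains to show that $K$ is directly decomposable in the latter case.

After a linear map we have coordinates $(t,y,z)\in\R\times\R^2\times\R^2$ with $U=\{z=o\}$ and $W=\{y=o\}$. Write
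\[
A=\{(t,y,o):y\in A',\ f_1(y)\le t\le f_2(y)\},\qquad B=\{(t,o,z):z\in B',\ k_1(z)\le t\le k_2(z)\},
\]
and put
\[
\Phi_j:=\int_{A'}e^{\tau f_j(y)+\eta\cdot y}dy,\qquad \Psi_j:=\int_{B'}e^{\tau k_j(z)+\omega\cdot z}dz .
\]
Integration in $t$ gives, at $\zeta=(\tau,\eta,\omega)$,
\[
\tau F_{A+B}=\Phi_2\Psi_2-\Phi_1\Psi_1,\qquad \tau F_{A-B}=\Phi_2\check\Psi_1-\Phi_1\check\Psi_2 .
\]
For purely imaginary $\zeta$ we have $\check\Psi_j=\overline{\Psi_j}$, and therefore
\begin{equation}\label{product}
|\tau|^2\bigl(|F_{A+B}|^2-|F_{A-B}|^2\bigr)=\bigl(|\Phi_2|^2-|\Phi_1|^2\bigr)\bigl(|\Psi_2|^2-|\Psi_1|^2\bigr).
\end{equation}
The left side vanishes. By analyticity, one of the two factors on the right vanishes identically. We may assume that it is the first; otherwise we exchange $A$ with $B$ and replace $L$ by $-L$.

The first factor does not involve $B$, so we are free to replace $B$ by another set. Let $\Delta$ be a triangle in the $(t,z_1)$-plane $E$. By \eqref{product}, applied to $A$ and $\Delta$, the four-dimensional bodies $A+\Delta$ and $A-\Delta$ have equal covariograms. They are neither translates nor reflections of each other, because neither $\Delta$ nor $A$ is centrally symmetric. By the case $n=4$, the body $A+\Delta$ is a direct sum of two planar bodies.

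By Lemma~\ref{split}, both $\Delta$ and $A$ split along the two planes of this decomposition. A triangle is directly indecomposable, so one of these planes is $E$. Call the other one $E'$. Then $A=A_1\oplus A_2$, where $A_1$ is parallel to $E'$ and $A_2$ is parallel to $E\cap U$, which is the $t$-axis. Since $\dim A=3$, we get $\dim A_1=2$ and $E'\subseteq U$. Hence $E'\cap W=\{o\}$, and $K=A_1\oplus(A_2+B)$.
\end{proof}

\section{Determination of polytopes}\label{sec:poly}

For polytopes the factorization can be carried out in a ring of exponential sums. The use of unique factorization for sets with equal autocorrelation goes back to Rosenblatt and Seymour \cite{RS}. We shall see that each facet which is parallel to neither of the resulting summands is a translate of the opposite facet.

Let $K$ be a polytope and let $g_L=g_K$. Then $L$ is a summand of $K-K$, hence a polytope. Let $\Gamma$ be the additive group generated by the vertices of $K$ and $L$. Let $\cA$ be the ring of finite sums
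\[
f=\sum_{x\in\Gamma}R_x(\zeta)e^{x\cdot\zeta}
\]
with rational coefficients $R_x\in\C(\zeta)$. The exponentials are linearly independent over $\C(\zeta)$, and $\Gamma$ is free of finite rank. So $\cA$ is a ring of Laurent polynomials over a field, and it has unique factorization.

The \emph{Newton polytope} $\cN(f)$ of $f\ne0$ is the convex hull of the exponents $x$ with $R_x\neq0$. For fixed $v$, the operation of keeping only the terms on the face $\cN(f)_v$ is multiplicative. Hence $\cN(fg)=\cN(f)+\cN(g)$, and $f$ is a unit exactly when $\cN(f)$ is a point.

Let $P$ be a polytope of any dimension with vertices in $\Gamma$. For $w$ parallel to $P$, the divergence theorem gives
\begin{equation}\label{div}
(w\cdot\zeta)F_P=\sum_G(w\cdot\nu_G)F_G,
\end{equation}
where $G$ runs over the facets of $P$ and $\nu_G$ is the outer unit normal of $G$ in the affine hull of $P$. By induction $F_P\in\cA$, and all its exponents are vertices of $P$; this is the familiar expansion of Brion \cite{Bri}. The growth of $F_P$ along real rays shows that $\cN(F_P)=P$.

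\begin{lemma}\label{sqfree}
The element $F_P$ is not divisible by the square of a non-unit.
\end{lemma}

\begin{proof}
Suppose that $f^2$ divides $F_P$ and $f$ is not a unit. Then $\cN(f)$ is a summand of $P$ of positive dimension. So there is $v$ such that $P_v$ is an edge and $\cN(f)_v$ is not a point. The terms of $F_P$ on $P_v$ form a binomial, which is then divisible by the square of a non-unit. Up to a unit this binomial is $X^q-R$, where $q\ge1$, $R\in\C(\zeta)\setminus\{0\}$, and $X$ is one of the variables for a suitable basis of $\Gamma$. Such a polynomial has no repeated factor.
\end{proof}

Let $\alpha$ now denote a greatest common divisor of $F_K$ and $F_L$ in $\cA$, and write $F_K=\alpha\beta$ and $F_L=\alpha\beta'$. Then $\beta\check\beta=\beta'\check\beta'$, with $\beta$ and $\beta'$ coprime. So $\beta'$ is a unit times $\check\beta$. After translating $L$ by an element of $\Gamma$, we have $F_L=R\alpha\check\beta$ with $R\in\C(\zeta)$. With $A:=\cN(\alpha)$ and $B:=\cN(\beta)$ we get
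\[
K=A+B,\qquad L=A-B.
\]
Let $Z$ be the subspace of vectors parallel to both $A$ and $B$.

\begin{lemma}\label{pairs}
Let $K_u$ be a facet, where $|u|=1$, and suppose that $w_A(u)>0$ and $w_B(u)>0$. Then $K_{-u}$ is a translate of $K_u$ by a vector of $Z$.
\end{lemma}

\begin{proof}
For $f\in\cA\setminus\{0\}$, replace $\zeta$ by $\zeta+\lambda u$ in the rational coefficients only, and expand at $\lambda=\infty$. Write the leading term as $\lambda^{\deg f}f^u$, with $f^u\in\cA$. Then $\deg$ is additive, $f\mapsto f^u$ is multiplicative, and $\cN(f^u)\subseteq\cN(f)$. Moreover $\deg\check f=\deg f$, and $(\check f)^u(\zeta)=\pm f^u(-\zeta)$.

If $w_P(u)=0$, the coefficients of $F_P$ do not depend on $\lambda$. Otherwise \eqref{div} and induction give $\deg F_P\le-1$. Now apply \eqref{div} with $w=u$ to $M\in\{K,L\}$. We find that $\deg F_M=-1$ exactly when at least one of $M_u,M_{-u}$ is a facet, and that in this case
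\begin{equation}\label{lead}
F_M^u=F_{M_u}-F_{M_{-u}},
\end{equation}
where a term is omitted if the face is not a facet. Since $F_K\check F_K=F_L\check F_L$, we have $\deg F_L=\deg F_K=-1$. So \eqref{lead} holds for both bodies.

Suppose first that $K_{-u}$ is not a facet. Then $\alpha^u\beta^u=F_{K_u}$, which forces $\cN(\alpha^u)\subseteq A_u$ and $\cN(\beta^u)\subseteq B_u$. So all exponents of $F_L^u$ lie in the hyperplane $u\cdot x=h_A(u)-h_B(u)$. Since $w_A(u)$ and $w_B(u)$ are positive, this hyperplane lies strictly between the two supporting hyperplanes of $L$ parallel to it. This contradicts \eqref{lead}.

Hence both $K_u$ and $K_{-u}$ are facets. Write $F_{K_u}=\delta f$ and $F_{K_{-u}}=\delta g$ with $f,g$ coprime, so that
\[
\alpha^u\beta^u=\delta\,(f-g).
\]
The Newton polytope of this product has width $w_K(u)$ in direction $u$. So $\cN(\alpha^u)$ and $\cN(\beta^u)$ have the positive widths $w_A(u)$ and $w_B(u)$ in that direction, whereas $\cN(\delta)$ has width zero. Therefore each of $\alpha^u$ and $\beta^u$ contains a prime factor of $f-g$, and $f-g$ is reducible.

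The subgroup $\Gamma_0:=\Gamma\cap u^\perp$ has a complement in $\Gamma$. Choosing a suitable basis of this complement, we can write $f-g$, up to a unit, as $f_0X^q-g_0$. Here $q\ge1$, $X$ is the exponential of a basis vector, and $f_0,g_0$ are associates of $f,g$ with exponents in $\Gamma_0$. They are coprime, and they are square-free by Lemma~\ref{sqfree}. If one of them had a prime factor, Eisenstein's criterion, in $X$ or in $X^{-1}$, would show that $f-g$ is irreducible. So $f$ and $g$ are units.

It follows that $K_u=K_{-u}+z$ for some vector $z$, and that $\cN(f-g)$ is a segment parallel to $z$. The Newton polytope of every prime factor of $f-g$ is then a segment parallel to $z$. Thus both $A$ and $B$ contain such a segment, and $z\in Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, case (iv)]
If $Z=\{o\}$, then $K=A\oplus B$. So $A$ or $B$ is a point, and $L$ is a translate of $-K$ or of $K$.

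If $Z=\R^n$, Lemma~\ref{pairs} shows that $S_K$ is even, so $K$ is centrally symmetric. By \eqref{basic} we then have $V(L)=V(\frac12(L-L))$. The equality case of the Brunn--Minkowski inequality shows that $L$ is centrally symmetric, and so it is a translate of $K$.

It remains to exclude $0<\dim Z<n$. Let $\pi$ be the orthogonal projection onto $Z^\perp$, and let $\varphi(s)$ be the $(\dim Z)$-dimensional volume of $K\cap(Z+s)$ for $s\in Z^\perp$. The distributional gradient of $\varphi$ is the image under $\pi$ of the vector measure $-(\pi\nu)\sigma$ on $\bd K$. Facets with normal in $Z^\perp$ project into the boundary of $\pi K$. By Lemma~\ref{pairs}, all other facets come in pairs that have opposite normals and differ by a translation in $Z$. Their contributions cancel, so $\varphi$ is constant in the interior of $\pi K$.

By the equality case of the Brunn--Minkowski inequality, the sections of $K$ over interior points $s$ have the form $K_0+x(s)$, with a fixed convex set $K_0\subseteq Z$ and $x(s)\in Z+s$. The convexity of $K$ forces the map $x$ to be affine. Hence $K=K_0\oplus x(\pi K)$, contrary to the assumption that $K$ is directly indecomposable.
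\end{proof}

\end{document}
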